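\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage{times}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cL}{\mathcal{L}}

\begin{document}
\title{On the norm of log-concave random matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{center}
\textbf{Abstract}
\end{center}

\begin{quotation}
The paper shows that an $m\times N$ matrix with an arbitrary isotropic
log-concave law has expected norm at most $C(\sqrt{m}+\sqrt{N})$. More
generally, the Gaussian norm bound of Bandeira, Boedihardjo and van Handel
holds, up to a universal constant, for every log-concave matrix. The proof
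follows a matrix Cauchy transform along a random characteristic.\bigskip
\end{quotation}

\section{Introduction}

A random matrix is log-concave if its law has a density $e^{-\rho}$ on the
affine hull of its support, where $\rho$ is convex and may take the value
$+\infty$. A typical case is
\begin{equation*}
X=\sum_{\alpha=1}^{n}\xi_{\alpha}A_{\alpha},
\end{equation*}
where the $A_{\alpha}$ are fixed matrices and the vector $\xi$ is uniformly
distributed in a convex body. The entries of such a matrix can depend on each
other in a complicated way, and its law need not have any symmetry.

Suppose that $X$ has size $m\times N$ and is \emph{isotropic}, which means
that its entries are centered, uncorrelated and of unit variance. If $X$ is
Gaussian, then
\begin{equation}
\E\|X\|\leq C(\sqrt{m}+\sqrt{N}).  \label{isotropic_bound}
\end{equation}
Here $\|\cdot\|$ is the operator norm. Throughout, $C,C_{1},c,c_{0},\ldots$
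denote positive universal constants. Does (\ref{isotropic_bound}) hold for
every isotropic log-concave law?

For matrices with independent columns this question is part of the sampling
problem of Kannan, Lov\'{a}sz and Simonovits, which was solved by Adamczak,
Litvak, Pajor and Tomczak-Jaegermann \cite{ALPT}. For laws that are invariant
under changes of sign of the entries, (\ref{isotropic_bound}) follows from the
Chevet-type inequality in \cite{ALLPT}. The same paper shows that this
inequality fails for general log-concave matrices.

To our knowledge, the question has remained open when neither assumption is
made. The usual net argument does not apply. A variable
$\langle x,Xy\rangle$ may exceed $\sqrt{N}$ with probability $e^{-C\sqrt{N}}$,
whereas a net has $e^{cN}$ points. The best general bound that we know comes
from the comparison theorem of Eldan and Lehec \cite{EL}. Together with a
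recent estimate of third moments (Lemma \ref{lemma_third} below), it gives
(\ref{isotropic_bound}) with an additional factor $\sqrt{\log(mN)}$. Their
theorem applies to all norms, and for the $\ell_{\infty}$ norm this factor is
necessary.

There is a similar gap for matrices with a general covariance. For a centered
Hermitian $d\times d$ random matrix $X$, put
\begin{equation*}
\sigma(X)^{2}=\|\E X^{2}\|,\qquad
v(X)^{2}=\sup\{\Var\Tr(FX):F=F^{\ast},\ \Tr F^{2}=1\}.
\end{equation*}
In the Gaussian case the non-commutative Khintchine inequality gives
$\E\|X\|\leq C\sigma(X)\sqrt{\log d}$. Bandeira, Boedihardjo and van Handel
\cite{BBvH} used free probability to remove the logarithm from the leading
term:
\begin{equation}
\E\|X\|\leq C\left[\sigma(X)+v(X)(\log d)^{3/2}\right].  \label{main_bound}
\end{equation}
For Gaussian matrices the exponent $3/2$ has since been reduced to $1/2$ in
\cite{BKNPW}. Brailovskaya and van Handel \cite{BrvH} extended the theory to
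sums of independent matrices, and \cite{BDM} treats a class of matrices with
non-linearly correlated entries. A general log-concave matrix has no structure
of this kind. The matrix inequalities that follow from a Poincar\'{e}
inequality \cite{HuT} do apply to it, but they keep a factor $\log d$ in front
of $\sigma(X)$.

Our main result is that \emph{inequality (\ref{main_bound}) holds for every
centered log-concave Hermitian matrix}. This is Theorem \ref{theorem_main},
and it implies (\ref{isotropic_bound}). Since $\E\|X\|\geq c\sigma(X)$, it
determines the expected norm up to a constant whenever
$v(X)(\log d)^{3/2}\leq\sigma(X)$. A diagonal matrix with independent
centered exponential entries shows that the exponent $3/2$ cannot be lowered
below $1$. We do not determine the best exponent or the best constant.

The method comes from the work of Kargin \cite{Ka} on free stochastic
differential equations. He applies the It\^{o} formula to the resolvent of the
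solution and obtains a first-order equation for its expectation, the Cauchy
transform. The characteristics of this equation lead to a functional equation,
from which the support of the spectrum can be read off without computing the
density.

In order to use this idea we need a process. Eldan's stochastic localization
\cite{E} reveals $X$ gradually. Let $X_{t}$ be the conditional mean of $X$ at
time $t$, and let $\cS_{t}[F]$ be the conditional mean of
$(X-X_{t})F(X-X_{t})$. Imagine that the unrevealed part $X-X_{t}$ is replaced
by a semicircular operator with twice its covariance. The matrix-valued Cauchy
transform $G$ of the resulting operator at a point $Z$ satisfies
\begin{equation}
G^{-1}+X_{t}+2\cS_{t}[G]=Z,  \label{functional_equation}
\end{equation}
see \cite{HT}. If this equation has a positive solution $G$, then
$X_{t}\leq Z$. (The same observation underlies Lehner's formula \cite{Leh}.)

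We prescribe the motion of $G$ by an equation of the form
\begin{equation*}
dG_{t}=G_{t}(dY_{t})G_{t}-G_{t}D_{t}G_{t}\,dt,
\end{equation*}
which is a damped version of the explosive equation in \cite{Ka}. Then
(\ref{functional_equation}) defines a random characteristic $Z_{t}$. For a
suitable noise $Y_{t}$, the large martingale terms in $dZ_{t}$ cancel, and the
characteristic stays bounded for a time that does not depend on the dimension.
After this time the conditional law is more log-concave than a Gaussian law
whose parameters we control.

The main difficulty is that $\cS_{t}$ is random. The conditional covariance
evolves like the geometric Brownian motion in \cite{Ka}, but its noise is not
free, and its norm can become large. It could, in principle, concentrate on
the top eigenvectors of $X_{t}$. The term $2\cS_{t}[G]$ in
(\ref{functional_equation}) lets us control this effect and the norm of
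$X_{t}$ by a single equation.

Related ideas have appeared before. Cauchy transforms serve as barriers in
\cite{BSS} and \cite{SV}, and random characteristics are used for Wigner
matrices in \cite{vSW}. Potentials built from a free model guide the
algorithms in \cite{WLZ}.

Section \ref{section_localization} collects the facts that we need about
log-concave measures and stochastic localization. Section
\ref{subsection_covariance} contains inequalities for the map $\cS_{t}$, and
Section \ref{subsection_equations} studies the characteristic. The main
theorem is proved in Section \ref{subsection_norm} and applied to examples in
Section \ref{subsection_examples}.

\section{Stochastic Localization\label{section_localization}}

\subsection{Log-concave measures}

We write $\|\cdot\|_{2}$ for the Hilbert--Schmidt norm. Inequalities between
Hermitian matrices refer to the positive semidefinite order, and a scalar
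stands for the corresponding multiple of the identity. For a finite family
$A=(A_{\alpha})$ of Hermitian matrices, let
\begin{equation*}
\sigma(A)=\Big\|\sum_{\alpha}A_{\alpha}^{2}\Big\|^{1/2},\qquad
v(A)=\sup_{|u|=1}\Big\|\sum_{\alpha}u_{\alpha}A_{\alpha}\Big\|_{2}.
\end{equation*}
Both quantities satisfy the triangle inequality. The number $v(A)^{2}$ is the
norm of the real matrix $(\Tr A_{\alpha}A_{\beta})$, so it does not matter
whether $u$ is real or complex. If $\xi$ is isotropic and
$X=\sum\xi_{\alpha}A_{\alpha}$, then $\sigma(X)=\sigma(A)$ and $v(X)=v(A)$.

Let $\xi$ be a log-concave vector. We will use two standard facts.

\emph{Borell's lemma} \cite{Bo}. If $q$ is a seminorm and
$\PP(q(\xi)\leq r)\geq2/3$, then $\E q(\xi)^{2}\leq Cr^{2}$. In particular,
$\E q(\xi)^{2}\leq C(\E q(\xi))^{2}$.

\emph{Harg\'{e}'s inequality} \cite{Ha}. Suppose that the density of $\xi$ is
the product of $e^{-\langle Bx,x\rangle/2}$, where $B>0$, and a log-concave
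function. Let $g$ be a standard Gaussian vector. Then, for every convex $f$,
\begin{equation}
\E f(\xi-\E\xi)\leq\E f(B^{-1/2}g).  \label{Harge}
\end{equation}
In particular, the covariance of $\xi$ is at most $B^{-1}$.

We also need a dimension-free bound on third moments. Neither the next lemma
nor its proof is ours. They are due to Letwin \cite{Let}, and a closely
related argument appears in the work of Chen and Klartag \cite{CK}. Since we
quote these two preprints from memory, we give the proof in full.

\begin{lemma}
\label{lemma_third}Let $\xi$ be an isotropic log-concave vector in $\R^{n}$,
and let $K_{\gamma}$ be the $n\times n$ matrix with entries
$K_{\alpha\beta\gamma}=\E[\xi_{\alpha}\xi_{\beta}\xi_{\gamma}]$. Then
$\sigma(K)^{2}=v(K)^{2}\leq8$.
\end{lemma}

\textbf{Proof:} By symmetry,
$(\sum_{\gamma}K_{\gamma}^{2})_{\alpha\beta}=\Tr K_{\alpha}K_{\beta}$, so
$\sigma(K)=v(K)$. It is enough to show that
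\begin{equation}
\Var\langle J\xi,\xi\rangle\leq8\|J\|_{2}^{2}  \label{quadratic}
\end{equation}
for every real symmetric $J$. Indeed, if $u$ is a real unit vector and
$J=\sum u_{\gamma}K_{\gamma}$, then
$\|J\|_{2}^{2}=\E[\langle u,\xi\rangle\langle J\xi,\xi\rangle]
\leq\sqrt{8}\|J\|_{2}$.

We can convolve the law with a small Gaussian, restrict it to a large ball and
make it isotropic again. Hence we may assume that $\xi$ has a density
$e^{-\rho}$ on a bounded open convex set, where $\rho$ is convex and is
bounded together with each of its derivatives. We may also assume that $J$ is
diagonal and invertible. Put $P=|J|$.

Under these assumptions there is a smooth convex function $\varphi$ on
$\R^{n}$ such that $\nabla\varphi$ pushes the probability measure
$\nu=e^{-\varphi}dy$ forward to the law of $\xi$. Its Hessian $H$ is positive
definite and bounded, and
\begin{equation}
\log\det H=\rho(\nabla\varphi)-\varphi .  \label{Monge}
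\end{equation}
For these facts see \cite{Kl}, in particular Theorem 1.1. Below, subscripts
denote derivatives, and $H^{kl}$ are the entries of $H^{-1}$. Define
\begin{equation*}
\cL f=\sum_{k,l}H^{kl}f_{kl}-\sum_{k}\rho_{k}(\nabla\varphi)f_{k},\qquad
[f,h]=\sum_{k,l}H^{kl}f_{k}h_{l}.
\end{equation*}
Then $\int h\cL f\,d\nu=-\int[f,h]\,d\nu$ for smooth $f$ and $h$, if $h$ has
compact support \cite{Kl}. Two differentiations of (\ref{Monge}) give
\begin{equation*}
\cL H=-H+H(\nabla^{2}\rho)H+Q,\qquad Q_{ij}=\Tr(H^{-1}H_{i}H^{-1}H_{j}).
\end{equation*}
Let $f=\Tr(PHPH)$ and $e=\sum_{k,l}H^{kl}\Tr(PH_{k}PH_{l})$. Since $\rho$ is
convex,
\begin{equation*}
\tfrac12\cL f=\Tr(PHP\,\cL H)+e\geq-f+\Tr(PHPQ)+e.
\end{equation*}
The last two terms are invariant under linear changes of coordinates, if $P$
is treated as a tensor with two upper indices. At a given point, choose
coordinates in which $H=I$ and $P$ is diagonal with entries $p_{i}$. Then
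\begin{equation*}
\Tr(PHPQ)=\sum_{i,j,k}p_{i}^{2}\varphi_{ijk}^{2}
\geq\sum_{i,j,k}p_{i}p_{j}\varphi_{ijk}^{2}=e.
\end{equation*}
Therefore $\frac12\cL f\geq2e-f$.

In order to integrate this inequality, take a smooth non-increasing function
$\psi$ that equals $1$ on $(-\infty,1]$ and $0$ on $[2,\infty)$. The function
$\chi=\psi(\varphi/r)$ has compact support. Since $\cL\varphi$ is bounded,
\begin{equation*}
\int[\chi,\chi]\,d\nu\leq-\frac{\|\psi'\|_{\infty}}{r}\int[\varphi,\chi]\,d\nu
=\frac{\|\psi'\|_{\infty}}{r}\int\chi\cL\varphi\,d\nu\rightarrow0
\quad\text{as }r\rightarrow\infty .
\end{equation*}
We have $[f,f]\leq4fe$. Hence, for $0<\varepsilon<1$,
\begin{equation*}
\int\chi^{2}(2e-f)\,d\nu\leq-\int\chi[f,\chi]\,d\nu
\leq\varepsilon\int\chi^{2}e\,d\nu
+\frac{\|f\|_{\infty}}{\varepsilon}\int[\chi,\chi]\,d\nu .
\end{equation*}
Letting $r\rightarrow\infty$ and then $\varepsilon\rightarrow0$, we obtain
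$2\int e\,d\nu\leq\int f\,d\nu$.

Now apply the Brascamp--Lieb inequality $\Var_{\nu}h\leq\int[h,h]\,d\nu$
\cite{BL} to each entry of $P^{1/2}HP^{1/2}$. Integration by parts shows that
$\int H\,d\nu=\E\xi\xi^{T}=I$, so the result is
$\int f\,d\nu-\|P\|_{2}^{2}\leq\int e\,d\nu$. It follows that
\begin{equation}
\int\|P^{1/2}HP^{1/2}\|_{2}^{2}\,d\nu=\int f\,d\nu\leq2\|J\|_{2}^{2}.
\label{Stein_bound}
\end{equation}

Finally, let $\eta=P^{1/2}\xi$. For a centered function $w$ of $\eta$, let
$\|w\|_{-1}$ be the supremum of $\E[w(\eta)h(\eta)]$ over locally Lipschitz,
square integrable $h$ with $\E|\nabla h(\eta)|^{2}\leq1$. Integration by parts
with respect to $\nu$ gives
\begin{equation*}
\E[\eta\,h(\eta)]=\int P^{1/2}HP^{1/2}\,(\nabla h)(P^{1/2}\nabla\varphi)\,d\nu .
\end{equation*}
By (\ref{Stein_bound}), $\sum_{i}\|\eta_{i}\|_{-1}^{2}\leq2\|J\|_{2}^{2}$.
Barthe and Klartag \cite[Proposition 10]{BK} proved that, for log-concave
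$\eta$, we have $\Var w\leq\sum_{i}\|\partial_{i}w\|_{-1}^{2}$ whenever $w$
and $\nabla w$ are square integrable and $\E\nabla w(\eta)=0$. The function
$w=\langle J\xi,\xi\rangle=\sum\pm\eta_{i}^{2}$ has
$\partial_{i}w=\pm2\eta_{i}$, and (\ref{quadratic}) follows. QED.

\subsection{The localization process}

Let $\mu$ be an isotropic log-concave measure on $\R^{n}$ with compact
support, and let $W_{t}$ be a standard Brownian motion in $\R^{n}$. Eldan
\cite[Section 2]{E} constructed an adapted process of probability measures
$\mu_{t}$, $t\geq0$, with $\mu_{0}=\mu$ and $\E\mu_{t}=\mu$, of the form
\begin{equation}
\mu_{t}(dx)\propto
\exp\left(\langle\ell_{t},x\rangle-\tfrac12\langle B_{t}x,x\rangle\right)\mu(dx),
\qquad B_{t}=\int_{0}^{t}\Gamma_{s}^{-1}ds.  \label{tilt}
\end{equation}
Here $\ell_{t}$ is a continuous process in $\R^{n}$, and $\Gamma_{t}>0$ is the
covariance of $\mu_{t}$. The mean $b_{t}$ and the covariance of $\mu_{t}$
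satisfy
\begin{equation}
db_{t}=\Gamma_{t}^{1/2}dW_{t},\qquad
d\Gamma_{t}=-\Gamma_{t}\,dt
+\sum_{\gamma}\Gamma_{t}^{1/2}K_{\gamma}\Gamma_{t}^{1/2}\,dW_{\gamma}.
\label{localization}
\end{equation}
In this equation, $K=K(t)$ is the family of third moments of
$\Gamma_{t}^{-1/2}(x-b_{t})$ under $\mu_{t}$. This vector is isotropic and
log-concave, so Lemma \ref{lemma_third} applies to $K(t)$ at all times.

Let $M_{t}=\sum_{\gamma}\int_{0}^{t}M_{\gamma}dW_{\gamma}$ be a Hermitian
$k\times k$ local martingale, and put
$\langle M\rangle_{t}=\int_{0}^{t}\sum_{\gamma}M_{\gamma}^{2}ds$. For
$\theta,r>0$, we have the well-known inequality (see \cite{BGM})
\begin{equation}
\PP\left(\lambda_{\max}\left(M_{t}-\tfrac{\theta}{2}\langle M\rangle_{t}\right)
\geq r\text{ for some }t\right)\leq ke^{-\theta r}.  \label{martingale}
\end{equation}
Indeed, the second derivative of $\Tr e^{H}$ in a direction $F$ is at most
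$\Tr(e^{H}F^{2})$. By the It\^{o} formula,
$\Tr\exp(\theta M_{t}-\frac{\theta^{2}}{2}\langle M\rangle_{t})$ is therefore a
positive supermartingale.

The following estimate is essentially contained in \cite{E}.

\begin{lemma}
\label{lemma_Gamma}Let $p\geq1$. With probability at least $1-ne^{-p}$, we
have $\Gamma_{t}\leq128p$ for all $t\geq0$.
\end{lemma}

\textbf{Proof:} Put $t_{1}=1/(64p)$, and let $\tau_{1}$ be the first time at
which $\|\Gamma_{t}\|=2$. Let $M$ be the martingale part of $\Gamma$, stopped
at $t_{1}\wedge\tau_{1}$. Up to this time,
\begin{equation*}
\sum_{\gamma}(\Gamma^{1/2}K_{\gamma}\Gamma^{1/2})^{2}
\leq\|\Gamma\|^{2}\sigma(K)^{2}\leq32,
\end{equation*}
so $\langle M\rangle\leq1/(2p)$. If $\tau_{1}\leq t_{1}$, then
$\lambda_{\max}(M_{\tau_{1}})\geq1$. By (\ref{martingale}) with $\theta=2p$
and $r=1/2$, this has probability at most $ne^{-p}$.

Otherwise, $\Gamma_{t}\leq2$ for $t\leq t_{1}$, and so $B_{t}\geq t_{1}/2$ for
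$t\geq t_{1}$. By (\ref{Harge}), $\Gamma_{t}\leq B_{t}^{-1}\leq128p$ for
$t\geq t_{1}$. QED.

\section{Log-concave Random Matrices}

\subsection{The covariance map\label{subsection_covariance}}

Fix Hermitian $d\times d$ matrices $A_{1}^{0},\ldots,A_{n}^{0}$, and let
$X=\sum\xi_{\alpha}A_{\alpha}^{0}$, where $\xi$ has the law $\mu$. Define
\begin{equation*}
X_{t}=\sum_{\alpha}(b_{t})_{\alpha}A_{\alpha}^{0},\qquad
A_{\alpha}=\sum_{\beta}(\Gamma_{t}^{1/2})_{\alpha\beta}A_{\beta}^{0}.
\end{equation*}
For a $d\times d$ matrix $F$, define
\begin{equation*}
\cS[F]=\sum_{\alpha}A_{\alpha}FA_{\alpha}
=\sum_{\alpha,\beta}(\Gamma_{t})_{\alpha\beta}A_{\alpha}^{0}FA_{\beta}^{0},
\qquad
T_{\gamma}[F]=\sum_{\alpha,\beta}K_{\alpha\beta\gamma}A_{\alpha}FA_{\beta}.
\end{equation*}
The objects $A$, $\cS$ and $T$ depend on $t$, although we usually do not show
this in the notation. The map $\cS$ preserves the order of Hermitian matrices,
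and $T_{\gamma}[F]$ is Hermitian if $F$ is. By (\ref{localization}), for
constant $F$,
\begin{equation}
dX_{t}=\sum_{\gamma}A_{\gamma}\,dW_{\gamma},\qquad
d\cS[F]=-\cS[F]\,dt+\sum_{\gamma}T_{\gamma}[F]\,dW_{\gamma}.  \label{dS}
\end{equation}

The next lemma will be used to estimate every It\^{o} correction below. Part
(v) is a version of the crossing estimate in \cite{BBvH}; compare
\cite[Proposition 1.3]{BKNPW}.

\begin{lemma}
\label{lemma_algebra}Let $F,G\geq0$, and let $Y=(Y_{1},\ldots,Y_{n})$ be
Hermitian. Then

(i) $\sigma(T[G])\leq\sqrt{8}\,\|\cS[G]\|$;

(ii) $v(T[G])^{2}\leq8\,v(A)^{2}\,\|G\|\,\|\cS[G]\|$;

(iii) $\sum_{\gamma}T_{\gamma}[G]\,F\,T_{\gamma}[G]\leq8\,\cS[G\,\cS[F]\,G]$;

(iv) $\sum_{\gamma}T_{\gamma}[GY_{\gamma}G]\leq\sqrt{8}\,\sigma(Y)\,\cS[G^{2}]$;

(v) $\sum_{\gamma}(\cS[GY_{\gamma}G])^{2}
\leq v(A)^{2}\,v(Y)^{2}\,\|G\|^{2}\,\cS[G^{2}]$.
\end{lemma}

\textbf{Proof:} Let $L$ be the block column with blocks $G^{1/2}A_{\alpha}$.
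Then $L^{\ast}L=\cS[G]$ and $T_{\gamma}[G]=L^{\ast}(K_{\gamma}\otimes I)L$.
Hence
\begin{equation*}
\sum_{\gamma}T_{\gamma}[G]^{2}
\leq\|L\|^{2}L^{\ast}\Big(\sum_{\gamma}K_{\gamma}^{2}\otimes I\Big)L
\leq8\|\cS[G]\|^{2},
\end{equation*}
which is (i).

For (ii), take a unit vector $u$ and put $J=\sum u_{\gamma}K_{\gamma}$, so that
$\|J\|_{2}^{2}\leq8$. Then
\begin{equation*}
\|L^{\ast}(J\otimes I)L\|_{2}^{2}
\leq\|L\|^{2}\sum_{\alpha}\Big\|G^{1/2}\sum_{\beta}J_{\alpha\beta}A_{\beta}\Big\|_{2}^{2}
\leq\|\cS[G]\|\,\|G\|\,v(A)^{2}\|J\|_{2}^{2}.
\end{equation*}

For the remaining parts, fix $x\in\mathbb{C}^{d}$ and put
$y_{\alpha}=GA_{\alpha}x$. The vector $y=(y_{\alpha})$ satisfies
$|y|^{2}=\langle x,\cS[G^{2}]x\rangle$. By the dual form of the bound
$v(K)^{2}\leq8$,
\begin{equation*}
\sum_{\gamma}\Big|\sum_{\alpha,\beta}K_{\alpha\beta\gamma}F^{1/2}A_{\alpha}y_{\beta}\Big|^{2}
\leq8\sum_{\alpha,\beta}|F^{1/2}A_{\alpha}y_{\beta}|^{2}.
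\end{equation*}
The two sides are the quadratic forms at $x$ of the two sides of (iii).

The quadratic form of the left-hand side of (iv) is
$\langle y,(\sum_{\gamma}K_{\gamma}\otimes Y_{\gamma})y\rangle$. The operator
in this formula is the product of the row $(K_{\gamma}\otimes I)$ and the
column $(I\otimes Y_{\gamma})$. Its norm is thus at most $\sigma(K)\sigma(Y)$.

For (v), let $w=(w_{\gamma})$ be any family of vectors in $\mathbb{C}^{d}$,
and let $e_{1},\ldots,e_{d}$ be the standard basis. Put
\begin{equation*}
P_{j}=\sum_{\alpha}(y_{\alpha})_{j}A_{\alpha},\qquad
Q_{i}=\sum_{\gamma}\overline{(w_{\gamma})_{i}}\,Y_{\gamma}.
\end{equation*}
Then
\begin{equation*}
\sum_{\gamma}w_{\gamma}^{\ast}\,\cS[GY_{\gamma}G]\,x
=\sum_{\alpha,\gamma}w_{\gamma}^{\ast}A_{\alpha}GY_{\gamma}y_{\alpha}
=\sum_{i,j}e_{i}^{\ast}P_{j}GQ_{i}e_{j}.
\end{equation*}
By the Cauchy--Schwarz inequality, the modulus of this sum is at most
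\begin{equation*}
\|G\|\Big(\sum_{j}\|P_{j}\|_{2}^{2}\Big)^{1/2}
\Big(\sum_{i}\|Q_{i}\|_{2}^{2}\Big)^{1/2}
\leq\|G\|\,v(A)\,v(Y)\,|y|\,|w|.
\end{equation*}
Taking the supremum over $|w|=1$ gives (v). QED.

\subsection{The Cauchy transform along a characteristic\label{subsection_equations}}

Given a Hermitian matrix $G$, define
\begin{equation}
Y_{\gamma}=A_{\gamma}+2T_{\gamma}[G],\qquad
\cY[F]=\sum_{\gamma}Y_{\gamma}FY_{\gamma},  \label{def_Y}
\end{equation}
and
\begin{equation}
R=\cS[G],\qquad U=\cS[G^{2}],\qquad V=\cS[GUG],\qquad D=300+U+2V.
\label{def_D}
\end{equation}
Consider the equation
\begin{equation}
dG=\sum_{\gamma}GY_{\gamma}G\,dW_{\gamma}-GDG\,dt,\qquad G_{0}=I.  \label{dG}
\end{equation}
Its coefficients are polynomials in $G$ whose own coefficients are continuous
adapted processes. Hence it has a unique positive definite solution up to the
time $\zeta$ at which the solution leaves every compact subset of the cone of
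positive definite matrices.

\begin{theorem}
\label{theorem_characteristic}For $t<\zeta$, define the characteristic by
$Z_{t}=G_{t}^{-1}+X_{t}+2\cS[G_{t}]$. Then
\begin{equation}
dZ_{t}=2\sum_{\gamma}\cS[GY_{\gamma}G]\,dW_{\gamma}+\Lambda\,dt,  \label{dZ}
\end{equation}
where
\begin{equation}
\Lambda=\big(\cY[G]-2R\big)+\big(D-2\cS[GDG]\big)
+2\sum_{\gamma}T_{\gamma}[GY_{\gamma}G].  \label{drift}
\end{equation}
Moreover,
\begin{equation}
\Lambda\leq300-\big(599-64\|R\|-2\sqrt{8}\,\sigma(Y)\big)U.
\label{drift_bound}
\end{equation}
\end{theorem}

The martingale terms of $X_{t}$ and of $\cS$ do not appear in (\ref{dZ}). By
Lemma \ref{lemma_algebra}(v), the martingale term that remains is small when
$v(A)$ is small. Apart from the constant $300$, all positive contributions to
the drift are multiples of the same matrix $U$, and the damping absorbs them.

\textbf{Proof:} The It\^{o} formula for the inverse gives
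\begin{equation*}
d(G^{-1})=-\sum_{\gamma}Y_{\gamma}\,dW_{\gamma}+\big(D+\cY[G]\big)dt.
\end{equation*}
The matrix $R=\cS[G]$ is bilinear in $\Gamma$ and $G$. By (\ref{dS}),
(\ref{dG}) and the product rule,
\begin{equation*}
dR=\sum_{\gamma}\big(T_{\gamma}[G]+\cS[GY_{\gamma}G]\big)dW_{\gamma}
+\Big(-R-\cS[GDG]+\sum_{\gamma}T_{\gamma}[GY_{\gamma}G]\Big)dt.
\end{equation*}
In the sum $d(G^{-1})+dX_{t}+2\,dR$, the terms $-Y_{\gamma}$, $A_{\gamma}$ and
$2T_{\gamma}[G]$ cancel by (\ref{def_Y}). This proves (\ref{dZ}) and
(\ref{drift}).

For $F\geq0$, Lemma \ref{lemma_algebra}(iii) gives
\begin{equation}
\cY[F]\leq2\cS[F]+8\sum_{\gamma}T_{\gamma}[G]\,F\,T_{\gamma}[G]
\leq2\cS[F]+64\,\cS[G\,\cS[F]\,G].  \label{Y_bound}
\end{equation}
With $F=G$, this shows that the first term in (\ref{drift}) is at most
$64\|R\|U$. Since $D\geq300+U$, we have $\cS[GDG]\geq300U+V$. Hence the second
term is at most $300-599U$. By Lemma \ref{lemma_algebra}(iv), the third term
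is at most $2\sqrt{8}\,\sigma(Y)U$. QED.

We can now show that the characteristic stays bounded. From here on,
\begin{equation*}
t_{0}=1/300,\qquad p=\lceil2\log d\rceil+30.
\end{equation*}

\begin{proposition}
\label{proposition_barrier}There is a universal constant $c_{0}>0$ with the
following property. Suppose that $n\leq d^{2}$, that every real linear
combination of the $A_{\alpha}^{0}$ has a spectrum symmetric about zero, and
that
\begin{equation*}
\sigma(A^{0})\leq1,\qquad v(A^{0})\leq c_{0}p^{-3/2}.
\end{equation*}
Then, with probability at least $0.9$, for all $t\leq t_{0}$,
\begin{equation}
\|X_{t}\|\leq5,\qquad\cS_{t}[I]\leq50,\qquad\Gamma_{t}\leq200p.
\label{good_event}
\end{equation}
\end{proposition}

\textbf{Proof:} Let $\tau$ be the minimum of $t_{0}$ and the first time before
$\zeta$ at which one of the following equalities holds:
\begin{equation}
\text{(a) }\|\Gamma_{t}\|=200p,\qquad
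\text{(b) }\|G_{t}\|=100p,\qquad
\text{(c) }\lambda_{\max}(Z_{t})=5.  \label{stopping}
\end{equation}
Initially $\Gamma_{0}=I$, $G_{0}=I$ and $Z_{0}\leq3$.

Before $\tau\wedge\zeta$ we have $G^{-1}+X_{t}+2R\leq5$, where $G^{-1}$ and
$R$ are positive semidefinite. Hence $X_{t}\leq5$. Since the spectrum of
$X_{t}$ is symmetric, we also have $X_{t}\geq-5$, and therefore
$G^{-1}+2R\leq10$. This gives
\begin{equation}
\|X_{t}\|\leq5,\qquad\tfrac{1}{10}\leq G\leq100p,\qquad R\leq5,\qquad
\cS[I]\leq10R\leq50.  \label{apriori}
\end{equation}
In particular $\tau<\zeta$, and (\ref{good_event}) holds on $[0,\tau]$. It
remains to show that each equality in (\ref{stopping}) is unlikely to hold at
time $\tau$. For (a), the probability is at most $ne^{-p}$ by Lemma
\ref{lemma_Gamma}.

Consider (b). By (\ref{dG}), the drift of $\Tr G^{p}$ equals
\begin{equation*}
-p\Tr(G^{p+1}D)+\frac{p}{2}\sum_{k=0}^{p-2}\sum_{\gamma}
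\Tr(G^{k+2}Y_{\gamma}G^{p-k}Y_{\gamma}).
\end{equation*}
Each trace in the double sum is at most $\Tr(G^{p}Y_{\gamma}G^{2}Y_{\gamma})$.
To see this, write it in an eigenbasis of $G$ and use the inequality
$x^{k}y^{p-2-k}+y^{k}x^{p-2-k}\leq x^{p-2}+y^{p-2}$. By (\ref{Y_bound}),
$\cY[G^{2}]\leq2U+64V\leq32D$. Hence the drift is at most
\begin{equation*}
p\Tr\big[G^{p}(16p-G)D\big]\leq16p\,(16p)^{p}\Tr D,
\end{equation*}
because $x^{p}(16p-x)\leq16(16p)^{p}$ for $x\geq0$.

By (\ref{apriori}), up to time $\tau$ we have $U\leq\|G\|R\leq500p$ and
$V\leq\|U\|U\leq(500p)^{2}$, so that $D\leq6\cdot10^{5}p^{2}$. The martingale
part of $\Tr G^{p}$ has a bounded integrand up to this time. Consequently,
\begin{equation*}
\E\Tr G_{\tau}^{p}\leq4\cdot10^{4}\,p^{3}(16p)^{p}d.
\end{equation*}
By Markov's inequality, the probability of (b) is at most
$4\cdot10^{4}p^{3}(0.16)^{p}d$. This is less than $de^{-p}$, since $p\geq30$.

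Consider (c). By (\ref{apriori}) and Lemma \ref{lemma_algebra}(i),
\begin{equation*}
2\sqrt{8}\,\sigma(Y)\leq2\sqrt{8}\,\big(\sqrt{50}+10\sqrt{8}\big)=200.
\end{equation*}
Also $64\|R\|\leq320$. Thus (\ref{drift_bound}) gives $\Lambda\leq300-U$ up to
time $\tau$.

Let $M$ be the martingale part of $Z$, stopped at $\tau$. We have
$v(A)^{2}\leq\|\Gamma_{t}\|v(A^{0})^{2}\leq200p\,v(A^{0})^{2}$. By Lemma
\ref{lemma_algebra}(ii),
\begin{equation*}
v(Y)\leq v(A)\big(1+2\sqrt{8\cdot100p\cdot5}\,\big)\leq130\sqrt{p}\,v(A).
\end{equation*}
Now Lemma \ref{lemma_algebra}(v) gives
\begin{equation*}
\frac{d\langle M\rangle}{dt}\leq4v(A)^{2}v(Y)^{2}\|G\|^{2}U
\leq C_{1}p^{5}v(A^{0})^{4}U\leq\frac{2}{p}U,
\end{equation*}
provided that $c_{0}$ is chosen so that $C_{1}c_{0}^{4}\leq2$. It follows that
\begin{equation*}
Z_{\tau}\leq3+300t_{0}+M_{\tau}-\int_{0}^{\tau}U\,dt
\leq4+M_{\tau}-\frac{p}{2}\langle M\rangle_{\tau}.
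\end{equation*}
By (\ref{martingale}) with $\theta=p$ and $r=1$, the probability of (c) is at
most $de^{-p}$.

Altogether, $\PP(\tau<t_{0})\leq(n+2d)e^{-p}\leq3e^{-30}$. QED.

\subsection{The bound on the norm\label{subsection_norm}}

\begin{theorem}
\label{theorem_main}Let $X$ be a centered Hermitian $d\times d$ random matrix
with a log-concave law, $d\geq2$. Then
\begin{equation*}
c\,\sigma(X)\leq\E\|X\|\leq C\left[\sigma(X)+v(X)(\log d)^{3/2}\right].
\end{equation*}
\end{theorem}

In the proof we use the Gaussian case in the form given in
\cite[Theorem 1.5 and Proposition 1.3]{BKNPW}. If $A'$ is a family of
Hermitian $d\times d$ matrices and $g$ is a standard Gaussian vector, then
\begin{equation}
\E\Big\|\sum_{\alpha}g_{\alpha}A_{\alpha}'\Big\|
\leq2\sigma(A')+6v(A')\sqrt{\log d}.  \label{Gaussian}
\end{equation}

\textbf{Proof of Theorem \ref{theorem_main}:} The lower bound follows from
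$\sigma(X)^{2}\leq\E\|X\|^{2}$ and Borell's lemma.

For the upper bound, we may assume that $X$ is bounded and not identically
zero. Indeed, we can condition $X$ on a large ball and subtract the new mean.
This preserves log-concavity, and $\E\|X\|$, $\sigma(X)$ and $v(X)$ are
recovered as the radius tends to infinity.

Next, replace $X$ by $X\oplus(-X)$. This does not change $\|X\|$ or
$\sigma(X)$, multiplies $v(X)$ by $\sqrt{2}$, and doubles $d$. Choosing
suitable coordinates in the linear span of the support, we can write
$X=\sum_{\alpha=1}^{n}\xi_{\alpha}A_{\alpha}^{0}$, where $n\leq d^{2}$ and the
law $\mu$ of $\xi$ is isotropic and log-concave. Every real linear combination
of the $A_{\alpha}^{0}$ has a symmetric spectrum.

Finally, divide $X$ by $\sigma(X)+c_{0}^{-1}p^{3/2}v(X)$. The assumptions of
Proposition \ref{proposition_barrier} are now satisfied, and we have to show
that $\E\|X\|\leq C$.

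Fix a path of the localization process on which (\ref{good_event}) holds, and
put $B=B_{t_{0}}$. By (\ref{tilt}) and the operator convexity of the inverse,
\begin{equation*}
B^{-1}\leq\frac{1}{t_{0}^{2}}\int_{0}^{t_{0}}\Gamma_{t}\,dt.
\end{equation*}
Let $A_{\alpha}'=\sum_{\beta}(B^{-1/2})_{\alpha\beta}A_{\beta}^{0}$. The map
$J\mapsto\sum J_{\alpha\beta}A_{\alpha}^{0}A_{\beta}^{0}$ preserves order, so
\begin{equation*}
\sigma(A')^{2}\leq\frac{1}{t_{0}^{2}}\Big\|\int_{0}^{t_{0}}\cS_{t}[I]\,dt\Big\|
\leq\frac{50}{t_{0}},\qquad
v(A')^{2}\leq\|B^{-1}\|v(A^{0})^{2}\leq\frac{200c_{0}^{2}}{t_{0}p^{2}}.
\end{equation*}
We apply (\ref{Harge}) to the measure $\mu_{t_{0}}$ and then use
(\ref{Gaussian}):
\begin{equation*}
\int\Big\|\sum_{\alpha}x_{\alpha}A_{\alpha}^{0}\Big\|\,\mu_{t_{0}}(dx)
\leq\|X_{t_{0}}\|+2\sigma(A')+6v(A')\sqrt{\log d}\leq C_{2}.
\end{equation*}
Such paths have probability at least $0.9$, and $\mu=\E\mu_{t_{0}}$. By
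Markov's inequality, $\PP(\|X\|>10C_{2})\leq0.2$. Borell's lemma now gives
$\E\|X\|\leq C$. QED.

\subsection{Examples\label{subsection_examples}}

We finish with three applications of Theorem \ref{theorem_main}.

\subsubsection{Uncorrelated entries}

\begin{proposition}
\label{proposition_entries}Let $(\xi_{ij})$ be a centered log-concave vector in
$\R^{m\times N}$ whose covariance is at most the identity. Let $w_{ij}$ be
real numbers, and let $X$ be the matrix with entries $w_{ij}\xi_{ij}$. Then
\begin{equation*}
\E\|X\|\leq C\Big[\max_{i}\Big(\sum_{j}w_{ij}^{2}\Big)^{1/2}
+\max_{j}\Big(\sum_{i}w_{ij}^{2}\Big)^{1/2}
+\max_{i,j}|w_{ij}|\,\log^{3/2}(m+N)\Big].
\end{equation*}
In particular, if all $w_{ij}=1$, then $\E\|X\|\leq C(\sqrt{m}+\sqrt{N})$.
\end{proposition}

The last statement answers the question raised in the introduction. For
independent Gaussian entries, the first inequality is due to Bandeira and van
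Handel \cite{BavH}, with $1/2$ in place of $3/2$.

\textbf{Proof:} Apply Theorem \ref{theorem_main} to the matrix
\begin{equation*}
\widetilde{X}=\begin{pmatrix}0&X\\X^{T}&0\end{pmatrix},
\end{equation*}
which has the same norm as $X$. For a real unit vector $x$,
\begin{equation*}
\E|X^{T}x|^{2}=\sum_{j}\Var\Big(\sum_{i}x_{i}w_{ij}\xi_{ij}\Big)
\leq\sum_{i,j}x_{i}^{2}w_{ij}^{2}\leq\max_{i}\sum_{j}w_{ij}^{2}.
\end{equation*}
The same argument applies with rows and columns exchanged. Hence
$\sigma(\widetilde{X})$ is bounded by the first two terms. In addition,
$v(\widetilde{X})^{2}\leq2\max w_{ij}^{2}$. For the last statement, note that
$\log^{3/2}(m+N)\leq C\sqrt{m+N}$. QED.

\subsubsection{Unitarily invariant norms}

For these norms the logarithm in the comparison theorem of \cite{EL} can be
removed, and the reverse inequality also holds.

\begin{proposition}
Let $X$ be an isotropic log-concave matrix in $\R^{m\times N}$, and let $X'$ be
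a matrix of the same size with independent standard Gaussian entries. Then,
for every unitarily invariant norm $q$,
\begin{equation*}
c\,\E q(X')\leq\E q(X)\leq C\,\E q(X').
\end{equation*}
\end{proposition}

\textbf{Proof:} Assume that $m\leq N$. Normalize $q$ so that it equals $1$ on
matrices whose $m$ singular values are all equal to $1$. Then
$\|X\|_{1}/m\leq q(X)\leq\|X\|$, where $\|\cdot\|_{1}$ is the trace norm. By
Proposition \ref{proposition_entries}, $\E q(X)\leq C\sqrt{N}$.

On the other hand, $\|X\|_{2}^{2}\leq\|X\|_{1}\|X\|$. By Borell's lemma and the
Cauchy--Schwarz inequality,
\begin{equation*}
cmN\leq(\E\|X\|_{2})^{2}\leq\E\|X\|_{1}\,\E\|X\|\leq Cm\sqrt{N}\,\E q(X).
\end{equation*}
Thus $\E q(X)$ lies between two universal multiples of $\sqrt{N}$. The same is
true for $X'$, which is also isotropic and log-concave. QED.

\subsubsection{Doubly stochastic matrices}

In the last example the rows are dependent, the columns are dependent, and
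there is no sign symmetry.

\begin{proposition}
Let $\Pi$ be uniformly distributed on the set of doubly stochastic
$N\times N$ matrices, $N\geq2$. Then its second singular value satisfies
$\E s_{2}(\Pi)\leq C/\sqrt{N}$.
\end{proposition}

Chatterjee, Diaconis and Sly \cite{CDS} showed that the singular values of
$\sqrt{N}(\Pi-\E\Pi)$ obey the quarter-circle law in the limit. Hence the order
$N^{-1/2}$ cannot be improved.

\textbf{Proof:} All entries of $\E\Pi$ equal $1/N$, and
$s_{2}(\Pi)=\|\Pi-\E\Pi\|$. The matrix $\Pi-\E\Pi$ is log-concave and lies in
the space of matrices with zero row and column sums, which has dimension
$(N-1)^{2}$. Permutations of rows and columns preserve its law and act
irreducibly on this space. Therefore its covariance is $s^{2}$ times the
orthogonal projection on this space, where
\begin{equation*}
(N-1)^{2}s^{2}=N^{2}\Var\Pi_{11}\leq CN^{2}(\E\Pi_{11})^{2}=C
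\end{equation*}
by Borell's lemma. Proposition \ref{proposition_entries}, applied to
$(\Pi-\E\Pi)/s$, gives $\E s_{2}(\Pi)\leq Cs\sqrt{N}\leq C/\sqrt{N}$. QED.

\end{document}
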